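\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bPsi}{\mathbf{\Psi}}
\newcommand{\sg}{\mathsf g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

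\begin{document}
\title[Stability of viscous relativistic stars]{Nonlinear stability of relativistic stars in first-order causal viscous hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spherically symmetric stars with a free surface in the first-order theory of relativistic viscous fluids of Bemfica, Disconzi, Noronha, and Kovtun, coupled to Einstein's equations. We prove that, for small viscosity, a static star with positive surface density is nonlinearly and exponentially stable if it satisfies Chandrasekhar's criterion and the transport coefficients satisfy one further inequality at the surface. If either condition is strictly violated, the star is nonlinearly unstable. The further inequality does not follow from causality and stability in Minkowski space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Neutron stars are one of the main reasons for studying viscous fluids in general relativity. Dissipation damps their oscillations, and it is expected to affect the remnants of their mergers \cite{Alford}. Before a theory of relativistic viscosity can be trusted in such situations, it should be able to describe a single star. A slightly disturbed star should exist for all time and return to equilibrium, unless it is too compact to support itself.

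For perfect fluids, the linear theory is classical. Chandrasekhar \cite{Chandra} reduced the radial stability of a static star to the positivity of a quadratic form. The turning point principle \cite{HTWW} locates the loss of stability at the maximum of the mass along the family of equilibria. Rigorous treatments are given in \cite{HLR,HL}; see also \cite{FoSch}. The free boundary problem is locally well-posed in several settings \cite{KE,MiaoSh}. Nonlinear stability is a different matter, since sound waves trapped in a perfect fluid star do not decay and are expected to steepen into shocks. In Newtonian gravity, viscosity removes this obstruction, and spherically symmetric viscous stars are known to be nonlinearly stable or unstable in accordance with the inviscid linear theory \cite{LXZ,JT,CLW}.

To ask the same question in relativity one needs a causal theory of viscosity. The theories of Eckart and of Landau and Lifshitz are acausal, and even their constant states are unstable \cite{HiLi85}. Bemfica, Disconzi, and Noronha \cite{BDN18,BDN19} and Kovtun \cite{Kovtun} showed that both defects can be removed by a suitable choice of \emph{hydrodynamic frame}.\footnote{A frame is a definition of the energy density and the velocity away from equilibrium. Changing it alters the transport coefficients, but not the physical shear and bulk viscosities.} The result is now called the BDNK theory. Bemfica, Disconzi, and Graber \cite{BDG} proved its local well-posedness in Sobolev spaces, for barotropic fluids in Minkowski space with density bounded away from zero. Coupling to Einstein's equations was achieved in \cite{BDN22,DS}. Freist\"uhler and Sroczinski \cite{FS} proved the nonlinear stability of constant states in Minkowski space. We refer to \cite{Review} for a survey and to \cite{Armas,Patel} for recent work on admissible frames and on first-order formulations.

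These theorems do not apply to a star, which is inhomogeneous, is held together by its own gravity, and has a moving boundary. There is also a structural difficulty. The M\"uller-Israel-Stewart theory has a positive energy that decreases along linear perturbations of an equilibrium \cite{HiLi83}. No such energy is known for the BDNK theory, whose stability has been deduced from the dispersion relation of plane waves. The closest results that we know of are the study of linear radial perturbations by Caballero and Yunes \cite{CY}, which is perturbative in the transport coefficients, and the numerical evolutions in \cite{Shum}.

In this paper we decide the nonlinear stability of static stars, in spherical symmetry and for small viscosity, apart from borderline cases. Stability holds precisely when Chandrasekhar's form is positive and a certain combination $\Xi$ of the transport coefficients is positive at the surface. In that case the solution exists globally and converges exponentially to the static star of the same mass. As far as we know, this is the first proof of nonlinear stability of a fluid star in general relativity. The condition on $\Xi$ appears to be new. There are frames that are causal and stable in Minkowski space in which it fails, and in such frames the star is unstable no matter how small the viscosity is.

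Two limitations should be stated. First, we only consider spherically symmetric perturbations, and we make no claim about the boundary value problem without symmetry. Second, the density at the surface is positive, as it is for self-bound matter \cite{Witten} or for a star with a solid or liquid outer layer. Gaseous boundaries lead to degenerate equations and are not covered.

\section{Equations of motion and statement of the results}

We use the energy-momentum tensor of \cite{BDG}, with a parameter $\kappa>0$ that measures the size of the viscous terms:
\begin{equation}\label{E:T}
\cT_{\alpha\beta}=(\varepsilon+\kappa A_1)u_\alpha u_\beta+(P+\kappa A_2)\Pi_{\alpha\beta}-2\kappa\eta\sigma_{\alpha\beta}+\kappa(u_\alpha Q_\beta+u_\beta Q_\alpha),
\end{equation}
where
\begin{gather*}
A_1=\chi_1\frac{u^\alpha\nabla_\alpha\varepsilon}{w}+\chi_2\nabla_\alpha u^\alpha,\qquad
A_2=\chi_3\frac{u^\alpha\nabla_\alpha\varepsilon}{w}+\chi_4\nabla_\alpha u^\alpha,\\
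Q_\alpha=\lambda\Big(\frac{c_s^2}{w}\Pi_\alpha^\mu\nabla_\mu\varepsilon+u^\mu\nabla_\mu u_\alpha\Big).
\end{gather*}
Here $u$ is the unit four-velocity, $\Pi=g+u\otimes u$, and $\sigma_{\alpha\beta}$ is the shear tensor of $u$. The pressure $P$ and the coefficients $\chi_i,\lambda,\eta$ are smooth functions of the energy density $\varepsilon$, and $w=\varepsilon+P$, $c_s^2=P'$. Inside the star we impose Einstein's equations, in units with $4\pi G_N=1$:
\begin{equation}\label{E:Einstein}
\mathrm{Ric}_{\alpha\beta}-\tfrac12\,\mathrm{Scal}\,g_{\alpha\beta}=2\cT_{\alpha\beta}.
\end{equation}
The exterior is vacuum. The surface is a timelike hypersurface across which the first and second fundamental forms are continuous. If $\mathfrak n$ is its normal, we require
\begin{equation}\label{E:BC}
u^\alpha\mathfrak n_\alpha=0,\qquad \cT_{\alpha\beta}\mathfrak n^\beta=0.
\end{equation}
The first condition says that the surface moves with the fluid. The second is forced by the junction conditions.

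The bulk viscosity is $\zeta=\chi_3-\chi_4+c_s^2(\chi_2-\chi_1)$. We also set
\begin{equation}\label{E:Xi}
\gamma=\chi_4-\tfrac43\eta,\qquad \nu=\zeta+\tfrac43\eta,\qquad \Xi=\chi_2\chi_3-\chi_1\gamma,\qquad c_3^2=c_s^2+\frac{\nu}{\chi_1+\lambda},
\end{equation}
and we let $c_1^2,c_2^2$ be the roots of
\begin{equation}\label{E:speeds}
\chi_1\lambda x^2-(\Xi+\lambda\chi_3+c_s^2\lambda\chi_2)x+c_s^2\lambda\gamma.
\end{equation}
These are the squared longitudinal characteristic speeds, denoted $\beta_\mp$ in \cite{BDG}. We make two assumptions.
\begin{itemize}
\item[(A1)] There is $\varepsilon_s>0$ with $P(\varepsilon_s)=0$. The function $P$ is smooth, with $0<c_s^2<1$, on a neighborhood of $[\varepsilon_s,\infty)$.
\item[(A2)] At all densities that occur in the star, $\chi_1>0$, $\zeta>0$, $0<\eta\le\lambda$, and $0<c_1^2<c_3^2<c_2^2\le1$.
\end{itemize}
Assumption (A2) is a strict form of the usual requirements that the theory be causal and that waves on a constant state be damped. It implies $\gamma>0$.

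Define $\psi=\int_{\varepsilon_s}^{\varepsilon}c_s^2w^{-1}d\varepsilon$. For each central density $\varepsilon_c>\varepsilon_s$, the Tolman-Oppenheimer-Volkoff equations
\begin{equation}\label{E:TOV}
\partial_rm=r^2\varepsilon,\qquad \partial_r\psi=-\sg,\qquad \sg=\frac{m+r^3P}{r^2\Gamma^2},\qquad \Gamma^2=1-\frac{2m}r>0,
\end{equation}
have a smooth solution that reaches $\varepsilon_s$ at a finite radius $R$; see \cite{RS}. Its mass is $\cM=m(R)$ and its metric is $-N^2dt^2+\Gamma^{-2}dr^2+r^2d\Omega^2$ with $N=e^{-\psi}$. The viscous terms in \eqref{E:T} vanish on this \emph{static star}, so it solves \eqref{E:Einstein}--\eqref{E:BC} for every $\kappa$. With $\dv\xi=r^{-2}\partial_r(r^2\xi)$, $\fd\xi=\dv\xi-\sg\xi$, and $d\mu=N\Gamma^{-1}r^2dr$, Chandrasekhar's form is
\begin{equation}\label{E:Q}
\cQ(\xi)=\int_0^Rw\big(c_s^2|\fd\xi|^2+\mathcal U|\xi|^2\big)\,d\mu,\qquad \mathcal U=\frac{2P}{\Gamma^2}-\frac{4\sg}{r}-\sg^2 .
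\end{equation}
It is defined on radial vector fields of class $H^1$. Let $\Lambda$ be its lowest eigenvalue with respect to the inner product $(\xi,z)_*=\int_0^R wN^{-2}\Gamma^{-2}\xi\bar z\,d\mu$.

We next describe time-dependent spherically symmetric solutions. Let $r$ be the area radius, $e_0=u$, and $e_1$ the outward radial unit vector orthogonal to $u$. Choose the time $t$ so that $e_1t=0$ and so that $t$ is proper time on the surface $r=R(t)$. Put
\[
U=e_0r,\qquad \rho=\cT(e_0,e_0),\qquad q=-\cT(e_0,e_1),\qquad y=r/R(t).
\]
We regard $\psi,\rho$ as radial functions and $U,q$ as radial vector fields on the unit ball $\{y\le1\}$ of $\mathbb R^3$. The \emph{state} of the star is
\[
\bPsi=(\psi,U,\rho,q,R)\in\cH^k:=H^{k+1}\times H^{k+1}\times H^k\times H^k\times\mathbb R .
\]
We will see that the state determines the metric, is not restricted by the Einstein constraints, and evolves by a closed system. It is called \emph{compatible} if the boundary conditions and their first $k-1$ time derivatives, computed from that system, hold. Near the stars considered below, the compatible states form a submanifold of $\cH^k$ of finite codimension.

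\begin{theorem}\label{T:main}
Let $k\ge3$ be an integer, and let $\bPsi_*$ be a static star. Assume \textup{(A1)}, \textup{(A2)}, and $\Xi(\varepsilon_s)\ne0$. There is $\kappa_0>0$ such that the following holds for every $0<\kappa<\kappa_0$.

\smallskip\noindent
\textup{(i)} Suppose that $\Lambda>0$ and $\Xi(\varepsilon_s)>0$. Then there are $\delta,\alpha,C>0$ such that every compatible $\bPsi_0$ with $\|\bPsi_0-\bPsi_*\|_{\cH^k}\le\delta$ is the initial state of a unique solution $\bPsi\in C([0,\infty);\cH^k)$ of \eqref{E:Einstein}--\eqref{E:BC}. Its exterior is a Schwarzschild spacetime of mass $\cM$, and
\[
\|\bPsi(t)-\bPsi_{\cM}\|_{\cH^k}\le Ce^{-\alpha t}\|\bPsi_0-\bPsi_{\cM}\|_{\cH^k},\qquad t\ge0,
\]
where $\bPsi_\cM$ is the static star of mass $\cM$ near $\bPsi_*$.

\smallskip\noindent
\textup{(ii)} Suppose that $\Lambda<0$ or $\Xi(\varepsilon_s)<0$. Then the linearized equations have an exponentially growing solution, with growth rate comparable to $\kappa^{-1}$ in the second case. Moreover, there is $\delta>0$ such that compatible states arbitrarily close to $\bPsi_*$ give rise to solutions that leave the ball of radius $\delta$ about $\bPsi_*$ in $\cH^k$.
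\end{theorem}

\begin{corollary}[Nonlinear turning point principle]\label{C:turning}
Assume \textup{(A1)}, \textup{(A2)}, and $\Xi(\varepsilon_s)>0$. Let $\varepsilon_*\in(\varepsilon_s,\infty]$ be the first critical point of $\varepsilon_c\mapsto\cM$. Every star with $\varepsilon_c<\varepsilon_*$ is stable for small $\kappa$, in the sense of \textup{(i)}. If $d\cM/d\varepsilon_c$ changes sign at $\varepsilon_*$, then every star with $\varepsilon_c$ slightly above $\varepsilon_*$ is unstable for small $\kappa$, in the sense of \textup{(ii)}.
\end{corollary}

Some comments are in order. The number $\kappa_0$ depends on the star and on the transport coefficients, and $\delta,\alpha,C$ also depend on $\kappa$. Smallness of $\kappa$ means that the relaxation times are short compared with the sound crossing time of the star, which is the regime the theory is meant to describe.

The quantity $\Xi/\chi_1$ is an instantaneous viscosity. It measures the response of the radial stress to compression when $\varepsilon$ and $\rho$ are held fixed; see \eqref{E:comp}. If $\chi_1=\chi_2$, then $\Xi=\chi_1\nu$ is automatically positive.

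Both signs of $\Xi$ occur, for any equation of state and any given $\eta,\zeta>0$. To see this, let $b=(1+c_s^2)/2$ and take
\[
\chi_1=\lambda=L,\qquad \gamma=bL,\qquad \chi_2=L-j,\qquad \chi_3=bL+\nu+c_s^2j,
\]
with $L$ a large constant. The choices $j=0$ and $j=2\nu/(b-c_s^2)$ give $\Xi=L\nu$ and $\Xi=-L\nu+O(1)$, respectively. The polynomial \eqref{E:speeds} is $L^2(x-c_s^2)(x-b)-x(L\nu+\Xi)$. In both cases it is positive at $x=0$ and $x=1$ and negative at $x=c_3^2$, so (A2) holds. Thus a star with $\Lambda>0$ is stable in one admissible frame and unstable in another frame with the same physical viscosities.

The proof goes as follows. We write the equations as a strictly hyperbolic system that is regular at the center. The surface may amplify the waves it reflects, but for small $\kappa$ the damping in the interior is stronger. This gives an energy estimate in which the top derivatives decay up to lower-order terms. It reduces both parts of the theorem to the location of the eigenvalues $\sigma$ of the linearized problem, which we study in three ranges. When $\kappa|\sigma|$ is small, we use the displacement of the mass shells, rather than that of the fluid, and recover Chandrasekhar's identity with a positive dissipation term. When $\kappa|\sigma|$ is of order one, an eigenfunction must concentrate at the surface, where the problem can be solved explicitly. This is where the sign of $\Xi$ enters. When $\kappa|\sigma|$ is large, the energy estimate applies.

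Several general techniques are borrowed. The weights that make the boundary dissipative are standard in boundary control \cite{BC}. The cross term in the energy, and its use in a nonlinear damping estimate, follow \cite{SK,MZ}. The passage from linear to nonlinear instability is in the spirit of \cite{GS}.

\section{A new system of equations}\label{S:system}

\subsection{The equations in the comoving frame}
Define $a$ and $H$ by $[e_0,e_1]=ae_0-He_1$, and set
\[
\Gamma=e_1r,\quad h=U/r,\quad \Theta=e_0\psi,\quad G=e_1\psi,\quad \vartheta=H+2h,\quad \varsigma=H-h.
\]
The Misner-Sharp mass $m$ is defined by $\Gamma^2=1+U^2-2m/r$, and we write $M=m/r^2$. The tensor \eqref{E:T} has the components
\begin{equation}\label{E:comp}
\begin{gathered}
\rho=\varepsilon+\kappa\Big(\frac{\chi_1}{c_s^2}\Theta+\chi_2\vartheta\Big),\qquad q=\kappa\lambda(a+G),\qquad p_r=p+4\kappa\eta h,\qquad p_t=p_r+2\kappa\eta\varsigma,\\
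p:=P+\kappa\Big(\frac{\chi_3}{c_s^2}\Theta+\gamma\vartheta\Big)=P+\frac{\chi_3}{\chi_1}(\rho-\varepsilon)-\kappa\frac{\Xi}{\chi_1}\vartheta,
\end{gathered}
\end{equation}
where $p_r$ and $p_t$ are the radial and tangential stresses. Where $\Gamma>0$, the components of \eqref{E:Einstein} along $e_0,e_1$ are equivalent to the equations of Misner and Sharp \cite{MS},
\begin{align}
e_0U&=a\Gamma-M-rp_r,& e_1U&=H\Gamma+rq,\label{E:U}\\
e_0m&=-r^2(\Gamma q+Up_r),& e_1m&=r^2(\Gamma\rho+Uq).\label{E:m}
\end{align}
The second equation in \eqref{E:U} gives $e_1h=\Gamma\varsigma/r+q$. Using this to remove the term $2(p_r-p_t)\Gamma/r$, we write $\nabla_\alpha\cT^{\alpha\beta}=0$ as
\begin{align}
e_0\rho+(e_1+2\Gamma/r)q+(\rho+p_r)\vartheta+4\kappa\eta\varsigma h+2aq&=0,\label{E:energy}\\
e_0q+e_1p+4\kappa(he_1\eta+\eta q)+(\rho+p_r)a+2(\vartheta-h)q&=0.\label{E:momentum}
\end{align}
The boundary conditions are $q=p_r=0$.

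Let $V=(\Theta,\vartheta,a,G)$. Let $\hat e_1$ act as $e_1$ on the scalars $\Theta,\vartheta$ and as $e_1+2\Gamma/r$ on the vectors $a,G$. The commutator relation, Raychaudhuri's equation, and \eqref{E:energy}--\eqref{E:momentum} give
\begin{align*}
e_0G-\hat e_1\Theta&=a\Theta-HG,\\
e_0\vartheta-\hat e_1a&=a^2-H^2-2h^2-(\rho+p_r+2p_t),\\
\chi_1c_s^{-2}e_0\Theta+\chi_2e_0\vartheta+\lambda\hat e_1(a+G)+\kappa^{-1}w(c_s^{-2}\Theta+\vartheta)&=f_1,\\
\lambda e_0(a+G)+\chi_3c_s^{-2}\hat e_1\Theta+\gamma\hat e_1\vartheta+\kappa^{-1}w(a+G)&=f_2,
\end{align*}
where $f_1,f_2$ are polynomials in $(\kappa,V,h)$ with coefficients smooth in $\psi$. Solving for $e_0V$, we obtain
\begin{equation}\label{E:V}
e_0V+\cA(\psi)\hat e_1V+\kappa^{-1}\cC(\psi)V=F(\kappa,\psi,V,h),
\end{equation}
with $F$ smooth up to $\kappa=0$. The vector $\cC(\psi)V$ vanishes whenever $c_s^{-2}\Theta+\vartheta=a+G=0$, and in particular when $V$ belongs to a static star. The boundary conditions read
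\begin{equation}\label{E:VBC}
\cB(\psi)V:=\big(a+G,\ \chi_3c_s^{-2}\Theta+\gamma\vartheta\big)=\big(0,\,-\kappa^{-1}P-4\eta h\big).
\end{equation}

\subsection{The reduced system}
We extend scalars as even functions, and radial vectors as odd functions, of $y\in[-1,1]$. Dunkl's operator
\[
Df(y)=f'(y)+\frac{f(y)-f(-y)}{y}
\]
is the gradient on the former and the divergence on the latter. In the coordinates $(t,y)$, with $n=e_0t$,
\begin{equation}\label{E:frame}
e_0=n\partial_t+R^{-1}(U-yn\dot R)\partial_y,\qquad e_1=\Gamma R^{-1}\partial_y,\qquad \hat e_1=\Gamma R^{-1}D,\qquad \dot R=U|_{y=1}.
\end{equation}

Given a state $\bPsi$ near $\bPsi_*$, we define $M$ and $n$ by
\begin{equation}\label{E:Mn}
DM=R\Big(\rho+\frac{qU}\Gamma\Big),\qquad \Gamma^2=1+U^2-2RyM,\qquad n=e^{\psi-\psi(1)}\exp\int_y^1\frac{Rq}{\kappa\lambda\Gamma}\,dy'.
\end{equation}
The odd solution $M$ is found by contraction, since $qU$ is small. We then define
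\begin{equation}\label{E:defV}
G=\frac{\Gamma D\psi}R,\qquad a=\frac q{\kappa\lambda}-G,\qquad \vartheta=\frac{DU}R-\frac{rq}\Gamma,\qquad \Theta=\frac{c_s^2}{\chi_1}\Big(\frac{\rho-\varepsilon}\kappa-\chi_2\vartheta\Big),
\end{equation}
and define $p,p_r,p_t$ by \eqref{E:comp}, with $H=\vartheta-2h$. These formulas express the $e_1$-equations in \eqref{E:U}--\eqref{E:m} and the relation $e_1\log n=-a$. The \emph{reduced system} consists of $e_0\psi=\Theta$, the first equation in \eqref{E:U}, equations \eqref{E:energy}--\eqref{E:momentum}, the equation for $\dot R$, and the boundary conditions $q=p_r=0$. In Section \ref{S:original} we show that it implies the remaining equations.

\section{Diagonalization}\label{S:diag}

In this section we freeze the coefficients of \eqref{E:V}, set $\kappa=1$, and drop $F$. We replace $e_0$ by $s\in\mathbb C$ and $\hat e_1$ by $\partial_z$, obtaining
\begin{equation}\label{E:frozen}
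sV+\cA\,\partial_zV+\cC V=0.
\end{equation}
A direct computation gives $\chi_1\lambda\det(s+\omega\cA+\cC)=\cP(s,\omega)$, where
\[
\cP=\chi_1\lambda(s^2-c_1^2\omega^2)(s^2-c_2^2\omega^2)+w(\chi_1+\lambda)s(s^2-c_3^2\omega^2)+w^2(s^2-c_s^2\omega^2).
\]

\begin{proposition}\label{P:diag}
The matrix $\cA$ has the simple eigenvalues $\pm c_1,\pm c_2$, and in an eigenbasis of $\cA$ the diagonal entries of $\cC$ are positive. Moreover, $\cP(s,il)\ne0$ if $l\in\mathbb R$, $\re s\ge0$, and $s\ne0$.
\end{proposition}

\begin{proof}
The eigenvalues are read off from the quartic part of $\cP$. As $l\to\infty$, the roots of $\cP(\cdot,il)$ are $\pm ic_jl-b_j+o(1)$, where
\[
b_j=\frac{w(\chi_1+\lambda)}{2\chi_1\lambda}\,\frac{c_j^2-c_3^2}{c_j^2-c_{3-j}^2}>0,\qquad j=1,2.
\]
By first-order perturbation theory, the $b_j$ are the diagonal entries of $\cC$.

Let $l\ne0$ and $\tau\in\mathbb R$. The imaginary part of $\cP(i\tau,il)$ vanishes only if $\tau=0$ or $\tau^2=c_3^2l^2$. The real part is positive in the first case. It is negative in the second, because $c_1<c_3<c_2$ and $c_s<c_3$. Hence no root crosses the imaginary axis, and all roots lie in $\re s<0$, as they do for large $|l|$. Finally, $\cP(s,0)=s^2(w+\chi_1s)(w+\lambda s)$.
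\end{proof}

For $s\ne0$, write $V=(s\varphi,\partial_zv,sv,\partial_z\varphi)$ and set
\[
q=\lambda(sv+\partial_z\varphi),\qquad p=(w+\chi_3c_s^{-2}s)\varphi+\gamma\partial_zv,\qquad \mathsf x=(\varphi,p),\qquad \mathsf y=(v,q).
\]
Then \eqref{E:frozen} is equivalent to
\begin{equation}\label{E:xy}
\partial_z\mathsf x=\mathsf J\mathsf y,\qquad \partial_z\mathsf y=\mathsf K\mathsf x,
\end{equation}
where
\[
\mathsf J=\begin{bmatrix}-s&\lambda^{-1}\\-ws&-s\end{bmatrix},\qquad
\mathsf K=\frac1\gamma\begin{bmatrix}-w-\chi_3c_s^{-2}s&1\\ c_s^{-2}\big(c_s^2w^2+w(c_s^2\chi_1+\nu)s+\Xi s^2\big)&-w-\chi_2s\end{bmatrix}.
\]
For $\re s\ge0$, $s\neq0$, Proposition \ref{P:diag} shows that $\mathsf{JK}$ has no eigenvalue in $(-\infty,0]$. Let $\omega_1,\omega_2$ be the square roots of its eigenvalues that have positive real part.

\begin{proposition}\label{P:surface}
Let $\re s\ge0$ and $s\ne0$. A solution of \eqref{E:xy} that is bounded on $z\le0$ is uniquely determined by $\mathsf x(0)$, which is arbitrary. If $\mathsf x(0)=(1,0)$, then
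\begin{equation}\label{E:Delta}
q(0)=\frac{s\,\Delta(s)}{c_s^2\gamma(\omega_1+\omega_2)},\qquad
\Delta(s)=\frac{c_s^2w^2}{s}+w(c_s^2\chi_1+\nu)+\Xi s+w\sqrt{c_s^2\gamma\,\frac{w+\chi_1s}{s+w/\lambda}} .
\end{equation}
If $\Xi>0$, then $\re\Delta>0$. If $\Xi<0$, then $\Delta$ changes sign on $(0,\infty)$. If $\Xi\ne0$, then $\cB$ is injective on the span of the eigenvectors of $\cA$ with negative eigenvalues.
\end{proposition}

\begin{proof}
The bounded solutions are those with $\partial_z\mathsf x=\sqrt{\mathsf{JK}}\,\mathsf x$. By the Cayley-Hamilton theorem, $\sqrt{\mathsf{JK}}=(\mathsf{JK}+\omega_1\omega_2)/(\omega_1+\omega_2)$, and therefore
\[
\mathsf y=(\omega_1+\omega_2)^{-1}(\mathsf K+\omega_1\omega_2\mathsf J^{-1})\,\mathsf x.
\]
We have $(\mathsf J^{-1})_{21}=w/(s+w/\lambda)$ and
\[
(\omega_1\omega_2)^2=\det\mathsf J\det\mathsf K=\frac{s^2(s+w/\lambda)(w+\chi_1s)}{c_s^2\gamma}.
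\]
Since $\omega_1\omega_2$ is continuous in $s$ and positive for $s>0$, this gives \eqref{E:Delta} with the principal square root. If $\Xi>0$, every term of $\Delta$ has nonnegative real part, and the second is positive. If $\Xi<0$, then $\Delta(0^+)=+\infty$ and $\Delta(+\infty)=-\infty$.

For the last statement, repeat the computation with $w=0$ and $s>0$. Then $\cC=0$, the values $V(0)$ of the bounded solutions fill the span in question, $\cB V=(q/\lambda,p)$, and $\Delta=\Xi s$.
\end{proof}

\section{Energy estimates}\label{S:energy}

\subsection{Preliminaries}
Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ denote the inner product and norm of $L^2([-1,1],y^2dy)$, and let $|f|_\partial=|f(1)|+|f(-1)|$. We have
\begin{equation}\label{E:D}
\la Df,v\ra+\la f,Dv\ra=\big[f\cdot v\big]_{-1}^1,\qquad [D,b]f=b'f+\frac{b(y)-b(-y)}y\,f(-y).
\end{equation}
In particular, $[D,b]$ is bounded on $L^2$ if $b\in C^1$. For even or odd $f$, the $H^j$ norm of the corresponding radial function or vector field is equivalent to $\|f\|_j=\sum_{i\le j}\|D^if\|$. Thus $H^j$ is an algebra for $j\ge2$, and smooth functions act smoothly on it. For odd $f$, the formula $f(y)/y=\int_0^1\tau^2(Df)(\tau y)\,d\tau$ gives
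\[
\|f/y\|_j+\|f\|_{j+1}\lesssim\|Df\|_j.
\]
We also use the trace inequality $|f|_\partial^2\lesssim\|f\|\,\|f\|_1$ and the norms $\tn{f}_j=\sum_{i\le j}\|\partial_t^if\|_{j-i}$.

Let $W=(D\psi,DU,\rho,q)$. Suppose that $\bPsi$ is near $\bPsi_*$, that $\psi,U,W$ are bounded in $\tn{\cdot}_j$ with $j\ge2$, and that $R$ is bounded in $C^j$. Then $\dot R=U|_{y=1}$ is bounded in $C^j$. By \eqref{E:Mn}, the functions $M,DM,n,Dn,h$ are bounded in $\tn{\cdot}_j$, and so are $U^2/y$ and
\[
D(U^2/y)=2(U/y)DU-3(U/y)^2.
\]
We call a quantity \emph{mild} if it is a smooth function of $y,R,\dot R,\psi,U,M,n,U^2/y$. A mild quantity and its $D$-derivative are then both bounded in $\tn{\cdot}_j$. By \eqref{E:defV}, the map $W\mapsto V$ is affine and invertible, with mild coefficients.

In the coordinates $(t,y)$, equation \eqref{E:V} becomes
\begin{equation}\label{E:Vy}
\partial_tV+\tilde\cA DV+\kappa^{-1}n^{-1}\cC(\psi)V=\tilde F,\qquad \tilde\cA=\frac{\Gamma\cA(\psi)+(U-yn\dot R)I}{nR},
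\end{equation}
where $\tilde F$ is a smooth function of $(\kappa,\psi,V,h,n,R,\dot R)$. Let $\cA_*$, $\cC_*$, $\cB_*$ be the values of $\tilde\cA$, $n^{-1}\cC$, $\cB$ on the star $\bPsi_*$. From now on we assume (A1), (A2), and $\Xi(\varepsilon_s)\ne0$.

\subsection{Main estimates}

\begin{lemma}\label{L:energy}
There are $\kappa_1,\delta_1,c_0,C>0$ with the following property. Let $\kappa<\kappa_1$. Let $\tilde\cA(t,y)$ be within $\delta_1$ of $\cA_*$ in $C^1$, and let $\cB(t)$ be within $\delta_1$ of $\cB_*$. Suppose that $V_1$ and $V_2=\partial_tV_1$ have the parity of $V$ and solve
\[
\partial_tV_j+\tilde\cA DV_j+\kappa^{-1}\cC_*V_j=F_j,\qquad j=1,2.
\]
Then there is a quadratic form $\cE$ in $(V_1,V_2)$ such that
\[
c_0\|V_2\|^2-C\kappa^{-2}\|V_1\|^2\le\cE\le C(\|V_2\|^2+\kappa^{-2}\|V_1\|^2)
\]
and
\begin{multline}\label{E:basic}
\frac{d\cE}{dt}+c_0\big(\kappa^{-1}\|V_2\|^2+|V_2|_\partial^2\big)\\
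\le C\big(\kappa\|F_2\|^2+\kappa^{-1}\|F_1\|^2+\kappa^{-3}\|V_1\|^2+\kappa^{-2}|V_1|_\partial^2+|\cB V_2(1)|^2\big).
\end{multline}
\end{lemma}

\begin{proof}
Let $\lambda_i$ and $\ell_i$ be the eigenvalues and normalized left eigenvectors of $\tilde\cA$. They depend smoothly on $\tilde\cA$, and $\lambda_i\neq0$. Choose smooth weights $\theta_i(y)>0$ that equal $K$ at $y=\operatorname{sign}\lambda_i$ and $1$ at the opposite endpoint. Set $\Sigma=\sum_i\theta_i\ell_i^T\ell_i$, so that $\Sigma\tilde\cA$ is symmetric. By \eqref{E:D},
\[
\frac d{dt}\la\Sigma V_2,V_2\ra=-\big[\Sigma\tilde\cA V_2\cdot V_2\big]_{-1}^1-2\kappa^{-1}\la\Sigma\cC_*V_2,V_2\ra+O\big(\|V_2\|^2+\|V_2\|\|F_2\|\big).
\]
By the last part of Proposition \ref{P:surface}, the incoming components of $V_2(1)$ are bounded by the outgoing ones and $|\cB V_2(1)|$. By parity, the same is true at $y=-1$. We can therefore fix $K$, independently of $\kappa$, so that
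\begin{equation}\label{E:flux}
\big[\Sigma\tilde\cA V_2\cdot V_2\big]_{-1}^1\ge c_0|V_2|_\partial^2-C|\cB V_2(1)|^2.
\end{equation}

Next let $\Omega(y)$ be a smooth matrix. Differentiate $\la\Omega V_1,V_2\ra$, integrate by parts, and substitute $DV_1=\tilde\cA^{-1}(F_1-V_2-\kappa^{-1}\cC_*V_1)$. This gives
\begin{multline*}
\frac d{dt}\la\Omega V_1,V_2\ra=\big\la(\Omega-\tilde\cA^T\Omega\tilde\cA^{-1})V_2,V_2\big\ra\\
+O\big((\kappa^{-1}\|V_1\|+\|F_1\|)\|V_2\|+\|V_1\|\|F_2\|+|V_1|_\partial|V_2|_\partial\big).
\end{multline*}
For $\tilde\cA=\cA_*$, the bilinear form in the first term has entries $\Omega_{ij}(1-\lambda_i/\lambda_j)$ in the eigenbasis. We choose $\Omega$ so that these equal the off-diagonal entries of $2\Sigma\cC_*$. The diagonal entries of $2\Sigma\cC_*$ are positive by Proposition \ref{P:diag}. Hence, for small $\delta_1$ and $\kappa_1$, Young's inequality shows that
\[
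\cE=\la\Sigma V_2,V_2\ra+\kappa^{-1}\la\Omega V_1,V_2\ra
\]
has the required properties. For weak solutions in $C(L^2)$ with $L^2$ traces, the computation is justified by Friedrichs' regularization.
\end{proof}

Given a solution $\bPsi$ and a static star $\bPsi_\cM$, we write
\[
d(t)=\|\bPsi(t)-\bPsi_\cM\|_{\cH^k},\qquad d_-(t)=\|\bPsi(t)-\bPsi_\cM\|_{\cH^{k-1}}.
\]

\begin{proposition}\label{P:damping}
For each sufficiently small $\kappa$ there are $\delta_2,\alpha_0,C>0$ with the following property. If $\bPsi$ solves \eqref{E:Einstein}--\eqref{E:BC} on $[0,T]$, and $d(t)+\|\bPsi_\cM-\bPsi_*\|_{\cH^k}\le\delta_2$ there, then
\begin{equation}\label{E:damping}
d(t)^2\le Ce^{-\alpha_0t}d(0)^2+Cd_-(t)^2+C\int_0^te^{-\alpha_0(t-\tau)}d_-(\tau)^2\,d\tau .
\end{equation}
The same estimate holds, without any smallness condition, for the equations linearized at $\bPsi_*$.
\end{proposition}

\begin{proof}
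In this proof $C$ may depend on $\kappa$, but $C_0$ may not. The evolution equations convert time derivatives into space derivatives. Hence the $\tn{\cdot}_k$ and $\tn{\cdot}_{k-1}$ norms of the deviations of $\psi,U,W,V$ from their static values are bounded by $Cd$ and $Cd_-$, respectively.

Let $V_1=\partial_t^{k-1}V$ and $V_2=\partial_t^kV$. Since $\tilde\cA$ is invertible, \eqref{E:Vy} and its time derivatives allow us to recover the space derivatives one at a time. This gives
\begin{equation}\label{E:elliptic}
d\le C(\|V_2\|+d_-).
\end{equation}
We apply Lemma \ref{L:energy} to the time derivatives of \eqref{E:Vy}. The terms of order $k-1$ satisfy $\|V_1\|+\|F_1\|\le Cd_-$ and $|V_1|_\partial^2\le Cdd_-$.

To estimate $F_2$, note first that the evolution equations for $\psi,U,m,R$ give
\[
\|\partial_t^k(\psi,U,M,R)\|\le Cd_-.
\]
Next apply $\partial_t^k$ to the identities $DU=R(\vartheta+rq/\Gamma)$ and $\partial_y\log n=-Ra/\Gamma$, where $q=\kappa\lambda(a+G)$, and integrate in $y$. We obtain
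\[
\|\partial_t^kh\|+\|\partial_t^kn\|+|\partial_t^k\dot R|\le C_0\|V_2\|+C(d_-+\delta_2d).
\]
Thus $\partial_t^k\tilde F$ and $[\partial_t^k,\tilde\cA]DV$ obey the same bound. Indeed, in their linear parts the coefficients are evaluated on the static star and are bounded independently of $\kappa$, while their quadratic parts are $O(\delta_2d)$. Since $\cC(\psi)$ annihilates the static value of $V$ for every $\psi$,
\[
\big\|\partial_t^k\big(n^{-1}\cC(\psi)V\big)-\cC_*V_2\big\|\le C\delta_2d.
\]
Altogether, $\|F_2\|\le C_0\|V_2\|+C(d_-+\delta_2d)$.

Differentiating \eqref{E:VBC} $k$ times expresses $\cB V_2(1)$ through the traces of at most $k$ time derivatives of $(\psi,U,R)$ and at most $k-1$ time derivatives of $V$. The trace inequality gives $|\cB V_2(1)|^2\le Cdd_-$.

Now take $\kappa$ so small that the term $\kappa C_0^2\|V_2\|^2$ is absorbed by the left side of \eqref{E:basic}, and then take $\delta_2$ small. Using \eqref{E:elliptic} we get $\cE'+\alpha_0\cE\le Cd_-^2$, and \eqref{E:damping} follows. The proof for the linearized equations is the same, without the quadratic terms.
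\end{proof}

\section{Local existence and uniqueness}\label{S:local}

Let $\cX\subset\cH^k$ be the closed subspace of data satisfying the linearized compatibility conditions at $\bPsi_*$.

\begin{proposition}\label{P:local}
For each $\kappa>0$ there are $\delta_0,T_0>0$ such that every compatible state within $\delta_0$ of $\bPsi_*$ is the initial value of a unique solution
\[
\bPsi\in\bigcap_{j\le k}C^j([0,T_0];\cH^{k-j})
\]
of the reduced system. The linearized system generates a strongly continuous semigroup on $\cX$. Near $\bPsi_*$, the compatible states form a smooth submanifold with tangent space $\cX$.
\end{proposition}

\begin{proof}
The function $h$ enters the equations for $\psi$ and $U$ only through $rh=U$ and $Uh$. By \eqref{E:D}, the reduced system therefore has the form
\begin{equation}\label{E:structure}
\partial_t(\psi,U)=\cA_0W+F_0,\qquad \partial_t(\rho,q)+\cA_1DW=F_1,\qquad \cB_0W=b_0\ \text{ at }y=1,
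\end{equation}
together with $\dot R=U|_{y=1}$. Here $\cA_0,\cA_1,F_0,\cB_0,b_0$ are mild, and $F_1$ is a smooth function of quantities bounded in $\tn{\cdot}_k$.

Applying $D$ to the first equation gives a first-order system for $W$. Modulo terms that do not contain $DW$, the reduced system yields
\[
e_0G=e_1\Theta,\qquad e_0\vartheta=\hat e_1a-\frac r\Gamma(e_1p+e_0q)=\hat e_1a.
\]
Hence the linear part of the map $W\mapsto V$ conjugates the principal matrix of this system to $\tilde\cA$ and carries the boundary operator to one equivalent to $\cB$. The system is thus symmetrizable, and its boundary is noncharacteristic. It has two incoming characteristics and two boundary conditions, which are strictly dissipative by \eqref{E:flux}.

Freeze $\cA_i,F_i,\cB_0,b_0$ at a given iterate. Near $y=\pm1$, the resulting linear problem for $W$ is a one-dimensional strictly dissipative boundary value problem, which is solved in \cite{RM} and \cite[Chapters 9, 11]{BS}. Near $y=0$ it is a symmetrizable Cauchy problem, to which Friedrichs' method applies because of \eqref{E:D}. The two solutions are patched using the finite speed of propagation. Commuting with $\partial_t^j$, $j\le k$, and recovering the space derivatives from the equation gives
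\[
\tn{W(t)}_k\le C\Big(\tn{W(0)}_k+\tn{\mathcal F(0)}_{k-1}+\int_0^t\tn{\mathcal F}_k\,d\tau+\|b_0\|_{H^k(0,t)}\Big),\qquad \mathcal F=(DF_0,F_1).
\]
We define the new $(\psi,U)$ and $R$ by integration in time. The first two components of $W$ then equal $D(\psi,U)$.

Restrict the iteration to a bounded set of functions with the time derivatives at $t=0$ prescribed by the data. On this set $\mathcal F$ is bounded in $\tn{\cdot}_k$ and $b_0$ is bounded in $C^k$, so the last two terms above are $O(T_0^{1/2})$. For small $T_0$ the set is preserved. The same estimate at order $k-1$, applied to differences, shows that the iteration is a contraction in the lower norm. This gives existence and uniqueness. Continuity in time at the top order follows from the linear theory, applied with the coefficients frozen at the limit. The linearized system is treated in the same way.

Finally, the derivative of the $j$th compatibility condition, $0\le j\le k-1$, has the leading term $\cB_*(-\cA_*)^jD^j\delta V(1)$. Its other terms involve boundary derivatives of lower order and the variation of the mass, which is an integral of the data. The matrices $\cB_*\cA_*^j$ have full rank. Using variations supported in a thin layer at the boundary, we see that the compatibility map is a submersion.
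\end{proof}

\section{Solution to the original system}\label{S:original}

\begin{proposition}\label{P:original}
A solution of the reduced system near $\bPsi_*$ gives a solution of \eqref{E:Einstein}--\eqref{E:BC}. The mass $\cM=m|_{y=1}$ is constant, and the exterior is the Schwarzschild spacetime of mass $\cM$.
\end{proposition}

\begin{proof}
Define the metric by declaring the frame \eqref{E:frame} orthonormal and $r=Ry$ the area radius. Since $e_1\log n=-a$, we have $[e_0,e_1]=ae_0-\hat He_1$ for some function $\hat H$. Let
\[
Z=e_0m+r^2(\Gamma q+Up_r).
\]
Differentiating $\Gamma^2=1+U^2-2m/r$ gives
\[
e_0\Gamma=aU+rq-\frac{Z}{r\Gamma},\qquad e_1\Gamma=HU+M-r\rho.
\]
Applying the commutator to $r$, we find $\hat H=H+Z/(r\Gamma^2)$. Now apply the commutator to $m$. The terms without $Z$ add up to $r^2$ times the sum of $\Gamma$ times \eqref{E:energy} and $U$ times \eqref{E:momentum}, so they vanish. What remains is
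\[
e_1Z=\big(rqU\Gamma^{-2}-a\big)Z.
\]
Since $Z=0$ at the center, $Z$ vanishes identically and $\hat H=H$.

It follows that \eqref{E:comp} are the components of \eqref{E:T}, that \eqref{E:U}--\eqref{E:m} hold, and that $\cT$ is divergence free. The difference of the two sides of \eqref{E:Einstein} is then a multiple of the metric on the spheres. It vanishes by the Bianchi identity, because $dr\ne0$.

At $y=1$ we have $q=p_r=0$, so $m$ is constant there. The surface has the induced metric $-dt^2+R^2d\Omega^2$. Its second fundamental form has the eigenvalues $\Gamma/R$ and $a=(\ddot R+\cM/R^2)/\Gamma$. These agree with the corresponding quantities for the hypersurface $r=R(t)$, parametrized by proper time, in the Schwarzschild spacetime of mass $\cM$.
\end{proof}

The linearization of this argument shows that solutions of the linearized reduced system satisfy the linearizations of all the equations in Section \ref{S:system}. In particular, they conserve the linearized mass.

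\section{The linearized problem}\label{S:modes}

In this section implicit constants are independent of $\kappa$ and $\sigma$. Thermodynamic and metric coefficients are evaluated on $\bPsi_*$.

\subsection{The equations for a mode}
Consider perturbations proportional to $e^{\sigma t}$, taken at fixed $r$. Put $s=\sigma/N$ and $\varphi=\delta\psi$. The quantities $U,q,\Theta,\vartheta,h$ vanish on the star, so we use the same letters for their perturbations. Let
\[
A=\chi_1c_s^{-2}\Theta+\chi_2\vartheta,\qquad S=\chi_3c_s^{-2}\Theta+\gamma\vartheta,\qquad \delta p_r=\delta p+4\kappa\eta h.
\]
Since $a=-G=\Gamma\sg$ on the star and $\delta\Gamma=-\delta m/(r\Gamma)$, the linearized equations are
\begin{gather}
\Theta=s\varphi-\sg U,\quad \vartheta=\dv U-\frac{rq}\Gamma,\quad \delta\rho=\frac w{c_s^2}\varphi+\kappa A,\quad \delta p=w\varphi+\kappa S,\label{E:L1}\\
\partial_r\delta m=r^2\delta\rho,\qquad s\,\delta m=-r^2(wU+\Gamma q),\label{E:L2}\\
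\Gamma\delta a=sU+\frac{\delta m}{r^2}+r\,\delta p_r+\frac{\sg\,\delta m}r,\qquad \frac q{\kappa\lambda}=\delta a+\Gamma\partial_r\varphi+\frac{\sg\,\delta m}{r\Gamma},\label{E:L3}\\
s\,\delta\rho+U\partial_r\varepsilon+\Gamma\dv q+w\vartheta+2\Gamma\sg q=0,\label{E:L4}\\
sq+\Gamma\partial_r\delta p+\frac{w\sg\,\delta m}{r\Gamma}+4\kappa(\Gamma h\,\partial_r\eta+\eta q)+\Gamma\sg(\delta\rho+\delta p_r)+w\,\delta a=0.\label{E:L5}
\end{gather}
A \emph{mode} is a nonzero solution that is regular at the center and satisfies
\begin{equation}\label{E:L6}
q=0,\qquad \delta p_r=w\sg\,\delta R,\qquad \sigma\,\delta R=U,\qquad \delta m+R^2w\,\delta R=0\qquad\text{at }r=R.
\end{equation}
The last condition says that the total mass is unchanged. It follows from the others if $\sigma\ne0$.

For $\sigma\ne0$, the second equation in \eqref{E:L2} eliminates $\delta m$, and the first is then equivalent to \eqref{E:L4}. The remaining equations express $\partial_r\mathsf x$ and $\dv\mathsf y$ in terms of
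\[
\mathsf x=(\varphi,\delta p),\qquad \mathsf y=(U/\Gamma,q).
\]
The coefficients are smooth, because $h$ is always multiplied by a function that vanishes at $r=0$. Solving the corresponding Volterra equations from the center, we see that the regular solutions of \eqref{E:L1}--\eqref{E:L5} form a two-dimensional space. It is parametrized by $\mathsf x(0)$ and depends continuously on $\sigma$.

\subsection{Low frequencies}
Define
\[
\xi=-\frac{\delta m}{r^2w},\qquad \varpi=\delta p-w\sg\xi,\qquad E=c_s^{-2}\Theta+\vartheta .
\]
By \eqref{E:L1}--\eqref{E:L2} and $\partial_rw=-w\sg(1+c_s^{-2})$,
\begin{equation}\label{E:xi}
s\xi=U+\frac{\Gamma q}w,\qquad \delta\rho=-w\,\fd\xi+\frac{w\sg}{c_s^2}\xi,\qquad \varpi=-c_s^2w\,\fd\xi+\kappa(S-c_s^2A).
\end{equation}
Moreover, $S-c_s^2A=-\nu\vartheta+(\chi_3-c_s^2\chi_1)E$. For a mode, $\delta R=\xi(R)$ and $\varpi+4\kappa\eta h=0$ at $r=R$. Let
\[
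\cD(\xi)=\int_0^R\Big(\zeta|\fd\xi|^2+\frac{4\eta}3\Big|\fd\xi-\frac{3\xi}r\Big|^2\Big)\frac{d\mu}N .
\]
Since $\zeta,\eta>0$, this form is comparable to $\|\xi\|_1^2$. We use the same letters $\cQ,\cD$ for the associated sesquilinear forms.

\begin{lemma}\label{L:low}
Let $\re\sigma\ge0$, and suppose that $\epsilon:=\kappa(1+|\sigma|)$ is sufficiently small. Every regular solution of \eqref{E:L1}--\eqref{E:L5} with $q(R)=0$ satisfies
\begin{equation}\label{E:qsmall}
\|q\|_1+\|E\|\lesssim\epsilon|\sigma|\big(|\sigma|\|\xi\|+\|\xi\|_1\big),\qquad \|\varpi\|_1\lesssim|\sigma|^2\|\xi\|+\|\xi\|_1 .
\end{equation}
For every radial vector field $z\in H^1$, it also satisfies
\begin{multline}\label{E:identity}
\sigma^2(\xi,z)_*+\cQ(\xi,z)+\kappa\sigma\cD(\xi,z)+\frac{R^2}{\Gamma}(\varpi+4\kappa\eta h)\bar z\Big|_{r=R}\\
=O\big(\kappa(\|q\|_1+\|E\|)\|z\|_1\big).
\end{multline}
\end{lemma}

\begin{proof}
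Substitute the first equation of \eqref{E:L3} and \eqref{E:xi} into \eqref{E:L5}. We use
\begin{equation}\label{E:dh}
\partial_rh=\frac\varsigma r+\frac q\Gamma
\end{equation}
and two consequences of \eqref{E:TOV},
\[
\partial_r\log\frac N\Gamma=\frac{rw}{\Gamma^2},\qquad \partial_r\sg=\frac{w-2M/r+rw\sg}{\Gamma^2}-2\sg^2.
\]
The result is
\begin{equation}\label{E:pulsation}
\frac{ws^2}{\Gamma^2}\xi+\frac\Gamma{N^2}\partial_r\Big(\frac{N^2}\Gamma(\varpi+4\kappa\eta h)\Big)+w\,\mathcal U\xi-\frac{4\kappa\eta\varsigma}r=0.
\end{equation}
Multiply by $\bar z\,d\mu$ and integrate by parts. This gives \eqref{E:identity} with the term $\kappa\sigma\cD$ omitted and with the right side
\[
\kappa\int_0^R\Big(\big(-\nu\vartheta+4\eta h+(\chi_3-c_s^2\chi_1)E\big)\fd\bar z+4\eta(\vartheta-3h)\frac{\bar z}r\Big)d\mu .
\]
By \eqref{E:L1} and \eqref{E:xi},
\begin{equation}\label{E:theta}
\vartheta=s\,\fd\xi-\frac\Gamma w\dv q+O(|q|),\qquad h=\frac{s\xi}r-\frac{\Gamma q}{wr}.
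\end{equation}
The terms containing $s\xi$ contribute exactly $-\kappa\sigma\cD(\xi,z)$. This proves \eqref{E:identity}.

We turn to \eqref{E:qsmall}. Let $\mathfrak s=\|q\|_1+|\sigma|\|\xi\|_1$, so that $\|\vartheta\|+\|h\|\lesssim\mathfrak s$. Equation \eqref{E:L4} reads
\[
wE+\kappa sA+\Gamma\dv q+2\Gamma\sg q=0,\qquad A=\chi_1E+(\chi_2-\chi_1)\vartheta.
\]
Since $\kappa|\sigma|$ is small, it follows that
\begin{equation}\label{E:E}
\Big\|E+\frac\Gamma w\dv q\Big\|\lesssim\|q\|+\kappa|\sigma|\mathfrak s,\qquad \|A\|+\|S\|\lesssim\mathfrak s.
\end{equation}
By \eqref{E:dh}, the term $\varsigma/r$ cancels in \eqref{E:pulsation}. Together with \eqref{E:xi}, this gives
\begin{equation}\label{E:varpi}
\|\varpi\|_1\lesssim|\sigma|^2\|\xi\|+\|\xi\|_1+\kappa\mathfrak s .
\end{equation}

Now eliminate $\delta a$ from \eqref{E:L5} using the second equation of \eqref{E:L3}. All terms containing $\varphi$ or $\delta m$ cancel, and we get
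\begin{equation}\label{E:q}
\Big(s+\frac w{\kappa\lambda}+4\kappa\eta\Big)q+\kappa\Gamma\partial_rS+\kappa\Gamma\sg(A+S+4\eta h)+4\kappa\Gamma h\,\partial_r\eta=0.
\end{equation}
Write $S=\chi_3E-(\chi_3-\gamma)\vartheta$. Use \eqref{E:theta} and \eqref{E:E}, and replace $\fd\xi$ by $-\varpi/(c_s^2w)$, with an error $O(\kappa\mathfrak s)$ in $L^2$. We find a smooth function $b$ such that
\[
\Big\|S+\frac{\gamma\Gamma}w\dv q-\sigma b\varpi\Big\|\lesssim\|q\|+\kappa|\sigma|\mathfrak s .
\]
Multiply \eqref{E:q} by $\bar q\,r^2/\Gamma$, integrate, and take the real part. Integrate by parts in the term $\partial_r(S-\sigma b\varpi)$; there is no boundary term, since $q(R)=0$. As $\gamma>0$ and $\re s\ge0$,
\[
\kappa^{-1}\|q\|^2+\kappa\|q\|_1^2\lesssim\kappa|\sigma|\|\varpi\|_1\|q\|+\kappa\big(\|q\|+\kappa|\sigma|\mathfrak s\big)\|q\|_1+\kappa\mathfrak s\|q\| .
\]
Therefore $\kappa^{-1}\|q\|+\|q\|_1\lesssim\kappa|\sigma|\|\varpi\|_1+\epsilon\mathfrak s$. Insert \eqref{E:varpi} and absorb the term $\epsilon\|q\|_1$. The bounds \eqref{E:qsmall} follow from this, \eqref{E:E}, and \eqref{E:varpi}.
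\end{proof}

In the setting of Lemma \ref{L:low}, $\xi=0$ implies that the whole solution vanishes. Indeed, $q=E=0$ by \eqref{E:qsmall}, then $U=\delta\rho=0$ by \eqref{E:xi}, and finally $\varphi=0$ by \eqref{E:L1}.

\subsection{Absence of growing modes}

\begin{proposition}\label{P:nomodes}
If $\Lambda>0$ and $\Xi(\varepsilon_s)>0$, then for small $\kappa$ there is no mode with $\re\sigma\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\kappa|\sigma|$ small.} Take $z=\xi$ in \eqref{E:identity}. The boundary term vanishes. Using \eqref{E:qsmall} we first obtain $|\sigma|\|\xi\|\lesssim\|\xi\|_1$, and then
\[
\sigma^2(\xi,\xi)_*+\cQ(\xi)+\kappa\sigma\cD(\xi)=O\big(\kappa\epsilon|\sigma|\|\xi\|_1^2\big).
\]
If $\sigma=0$, then $\cQ(\xi)=0$, so $\xi=0$. Otherwise divide by $\sigma$ and take the real part:
\[
\re\sigma\,\Big((\xi,\xi)_*+\frac{\cQ(\xi)}{|\sigma|^2}\Big)+\kappa\cD(\xi)=O\big(\kappa\epsilon\|\xi\|_1^2\big).
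\]
For small $\epsilon$ this forces $\xi=0$. Hence there is $K_0>0$ such that, for small $\kappa$, no mode has $\re\sigma\ge0$ and $\kappa|\sigma|\le K_0$.

\smallskip
\emph{Step 2: $\kappa|\sigma|$ large.} Let $\kappa|\sigma|\ge K_1$. By \eqref{E:L1}--\eqref{E:L2},
\[
\|U\|_1+\|h\|+|\sigma|\big(\|\varphi\|+\|\delta m/r^2\|\big)\lesssim\|\delta V\|.
\]
Linearizing \eqref{E:V} and \eqref{E:VBC}, we therefore get
\[
\|(\sigma+\cA_*D+\kappa^{-1}\cC_*)\delta V\|\lesssim\|\delta V\|,\qquad |\cB_*\delta V(1)|\lesssim(\kappa|\sigma|)^{-1}|\delta V|_\partial+\|\delta V\|.
\]
Apply Lemma \ref{L:energy} to the real and imaginary parts of $V_1=e^{\sigma t}\delta V$, and add the results. The total energy is a constant multiple of $e^{2t\re\sigma}$, and it is nonnegative if $K_1$ is large. Its derivative is therefore nonnegative, and
\[
\kappa^{-1}|\sigma|^2\|\delta V\|^2+|\sigma|^2|\delta V|_\partial^2\lesssim\big(|\sigma|^2+\kappa^{-3}\big)\|\delta V\|^2+\kappa^{-2}|\delta V|_\partial^2 .
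\]
For large $K_1$ and small $\kappa$ this gives $\delta V=0$, so the mode vanishes.

\smallskip
\emph{Step 3: $K_0\le\kappa|\sigma|\le K_1$.} In this range, \eqref{E:L1}--\eqref{E:L5} take the form
\begin{equation}\label{E:layer}
\kappa\Gamma\partial_r\mathsf x=\mathsf J\mathsf y+O\big(\kappa(|\mathsf x|+|\mathsf y|)\big),\qquad \kappa\Gamma\dv\mathsf y=\mathsf K\mathsf x+O\big(\kappa(|\mathsf x|+|\mathsf y|)\big).
\end{equation}
Here $\mathsf J,\mathsf K$ are the matrices in \eqref{E:xy}, evaluated at the local density and with $s$ replaced by $\kappa\sigma/N$. The boundary conditions are $q=0$ and $\delta p=O(\kappa|\mathsf y|)$.

Suppose there are modes along a sequence $\kappa\to0$. Normalize them so that $\max(|\mathsf x|+|\mathsf y|)=1$, and let $r_\kappa$ be a point where the maximum is attained. By \eqref{E:layer} they are uniformly Lipschitz in the variable $r/\kappa$; near the center we use $\mathsf y=r^{-2}\int_0^r\tau^2\dv\mathsf y\,d\tau$. After passing to a subsequence, $\kappa\sigma$ converges to a nonzero number with nonnegative real part, and the modes, rescaled about $r_\kappa$, converge to a nonzero bounded solution of a problem with constant coefficients. There are three cases.
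\begin{itemize}
\item If $r_\kappa/\kappa$ and $(R-r_\kappa)/\kappa$ tend to infinity, the limit solves \eqref{E:xy} on the line. This is impossible, since $\mathsf{JK}$ has no eigenvalue in $(-\infty,0]$.
\item If $r_\kappa/\kappa$ stays bounded, the limit $\mathsf x$ is a bounded solution of $\Delta_{\mathbb R^3}\mathsf x=\mathsf{JK}\mathsf x$. The Fourier transform gives $\mathsf x=0$ for the same reason, and then $\mathsf y=0$.
\item If $(R-r_\kappa)/\kappa$ stays bounded, the limit solves \eqref{E:xy} on $z\le0$, with $p(0)=q(0)=0$. It vanishes by Proposition \ref{P:surface}, because $\Xi(\varepsilon_s)>0$.
\end{itemize}
Each case is a contradiction.
\end{proof}

\subsection{Growing modes}

\begin{proposition}\label{P:growing}
If $\Lambda<0$ or $\Xi(\varepsilon_s)<0$, then for small $\kappa$ there is a mode with $\sigma>0$. In the second case $\sigma$ can be taken comparable to $\kappa^{-1}$.
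\end{proposition}

\begin{proof}
Suppose first that $\Lambda<0$. Let $z_0$ be an eigenfunction for $\Lambda$. It satisfies $\fd z_0(R)=0$, so $z_0(R)\ne0$. Let $I$ be a short closed interval centered at $\sigma_0=\sqrt{-\Lambda}$. Consider real regular solutions with $\sigma\in I$, $q(R)=0$, and $\|\xi\|_1=1$, and let $\kappa\to0$.

By Lemma \ref{L:low}, $\varpi$ is bounded in $H^1$, and $\|\varpi+c_s^2w\,\fd\xi\|\to0$. Along a subsequence, $\xi$ therefore converges in $H^1$ and $\varpi(R)$ converges. The limit is a nonzero regular solution of \eqref{E:pulsation} with $\kappa=0$. Such solutions form a line that depends continuously on $\sigma$, so the limit is close to a multiple of $z_0$ if $I$ is short. In particular, $\xi(R)\ne0$. The limit of \eqref{E:identity} gives
\[
(\sigma^2-\sigma_0^2)(\xi,z_0)_*=-R^2\Gamma(R)^{-1}\varpi(R)z_0(R).
\]
Hence the limiting value of $\varpi(R)/\xi(R)$ has opposite signs at the two ends of $I$.

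It follows that, for small $\kappa$ and $\sigma\in I$, only the zero solution satisfies $q(R)=\xi(R)=0$. Since the regular solutions form a two-dimensional space, there is a unique one with $q(R)=0$ and $\xi(R)=1$, and it is continuous in $\sigma$. For this solution, $(\varpi+4\kappa\eta h)(R)$ changes sign on $I$. A zero gives a mode.

Suppose next that $\Xi(\varepsilon_s)<0$. Choose a compact interval $I\subset(0,\infty)$ at whose ends the function $\Delta$ in \eqref{E:Delta} has opposite signs, and let $\kappa\sigma\in I$. Impose the conditions
\[
\varphi(R)=1,\qquad (\varpi+4\kappa\eta h)(R)=0.
\]
A bounded solution of \eqref{E:xy} on $z\le0$ with $\mathsf x(0)=0$ vanishes. Hence the argument of Step 3 above shows that, for small $\kappa$, the homogeneous version of this problem has only the zero solution. The problem itself then has a unique solution, continuous in $\sigma$. The same argument shows that this solution is bounded uniformly in $\kappa$. After rescaling about $r=R$, it converges to the solution of Proposition \ref{P:surface} with $\mathsf x(0)=(1,0)$. By \eqref{E:Delta}, $q(R)$ changes sign on $I$ for small $\kappa$, and a zero gives a mode.
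\end{proof}

\subsection{The family of static stars}
The following statement is classical \cite{HTWW}. We include a proof for stars with positive surface density. Write $\cM'=d\cM/d\varepsilon_c$.

\begin{lemma}\label{L:static}
If $\Lambda>0$, then $\cM'\ne0$. Moreover, $\Lambda>0$ for $\varepsilon_c<\varepsilon_*$. If $\cM'$ changes sign at $\varepsilon_*$, then $\Lambda<0$ for $\varepsilon_c$ slightly above $\varepsilon_*$.
\end{lemma}

\begin{proof}
Differentiating the static star with respect to $\varepsilon_c$ gives a solution of \eqref{E:L1}--\eqref{E:L5} with $\sigma=0$ and $U=q=0$. Its displacement $\xi_0$ is not zero, because the central density varies. At the surface, $\delta p=w\sg\,\delta R$ and $\cM'=R^2w(\delta R-\xi_0)$. Thus $\varpi(R)=\sg\cM'/R^2$, and \eqref{E:identity} becomes
\begin{equation}\label{E:static}
\cQ(\xi_0,z)=-\sg(R)\Gamma(R)^{-1}\cM'\,\bar z(R)\qquad\text{for all }z.
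\end{equation}
Eigenfunctions of $\cQ$ do not vanish at $R$. Hence $0$ is an eigenvalue if and only if $\cM'=0$.

As $\varepsilon_c\downarrow\varepsilon_s$, we have $R\to0$ while $\mathcal U$ stays bounded. Since $\int|\xi|^2d\mu\lesssim R^2\int|\fd\xi|^2d\mu$, it follows that $\Lambda>0$ for small stars. By continuity, $\Lambda>0$ up to $\varepsilon_*$. If $\varepsilon_*$ is finite, then $\Lambda=0$ there, with eigenfunction $\xi_0$. For nearby $\varepsilon_c$, take $z$ in \eqref{E:static} to be the lowest eigenfunction. The left side is $\Lambda(\xi_0,z)_*$, and neither $(\xi_0,z)_*$ nor $z(R)$ vanishes. Thus $\Lambda$ changes sign together with $\cM'$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

Fix $\kappa$ so small that the results of Sections \ref{S:energy} and \ref{S:modes} apply. Constants may now depend on $\kappa$.

\subsection{The linear semigroup}
Let $\mathfrak T(t)$ be the linearized evolution on $\cX$. The embedding $\cH^k\subset\cH^{k-1}$ is compact. Hence, along any weakly null sequence of data, the terms with $d_-$ in \eqref{E:damping} tend to zero. It follows that the essential norm of $\mathfrak T(t)$ is at most $Ce^{-\alpha_0t/2}$.

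For a semigroup with negative essential growth bound, the spectrum of the generator in $\re\sigma\ge0$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Corollary IV.2.11, Theorem V.3.1]{EN}.

Let $\cX_0\subset\cX$ be the invariant subspace on which the linearized mass vanishes. After passing from fixed $y$ to fixed $r$, the eigenvectors in $\cX_0$ are exactly the modes of Section \ref{S:modes}. In case (i), Proposition \ref{P:nomodes} therefore gives
\begin{equation}\label{E:lindecay}
\|\mathfrak T(t)\|_{\cX_0\to\cX_0}\le Ce^{-\alpha_1t}
\end{equation}
for some $\alpha_1>0$. In case (ii), Proposition \ref{P:growing} gives a positive eigenvalue.

\subsection{Small solutions}
We have $d_-(t)\le d(0)+C\int_0^td$. Together with \eqref{E:damping} and Gr\"onwall's inequality, this gives $d(t)\le C_Td(0)$ on $[0,T]$, as long as the solution stays close to $\bPsi_*$. By Propositions \ref{P:local} and \ref{P:original}, for every $T$ all sufficiently small compatible perturbations therefore exist on $[0,T]$.

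Consider solutions $\bPsi^j$ and static stars $\bPsi_{\cM_j}\to\bPsi_*$, with distances $d^j$ such that $0<d^j(0)\to0$. The functions
\[
\mathbf\Phi^j=(\bPsi^j-\bPsi_{\cM_j})/d^j(0)
\]
are bounded in $C([0,T];\cH^k)\cap C^1([0,T];\cH^{k-1})$. A subsequence converges in $C([0,T];\cH^{k-1})$, and weakly in $\cH^k$ at each time, to a solution $\mathbf\Phi$ of the linearized problem. The compatibility conditions and the mass are smooth functions on $\cH^k$. Hence $\mathbf\Phi(0)$ lies in the unit ball of $\cX$, and it lies in $\cX_0$ if $\bPsi^j$ has mass $\cM_j$. By uniqueness, $\mathbf\Phi(t)=\mathfrak T(t)\mathbf\Phi(0)$. Passing to the limit in \eqref{E:damping}, we obtain
\begin{equation}\label{E:limit}
\limsup_{j}\frac{d^j(T)^2}{d^j(0)^2}\le Ce^{-\alpha_0T}+C\|\mathbf\Phi(T)\|^2_{\cH^k}+C\int_0^Te^{-\alpha_0(T-\tau)}\|\mathbf\Phi(\tau)\|_{\cH^k}^2\,d\tau,
\end{equation}
with $C$ independent of $T$.

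\subsection{Stability}
By Lemma \ref{L:static}, the static stars near $\bPsi_*$ are smoothly parametrized by their mass. We compare each solution with the star of the same mass, so that $d(0)\le C\|\bPsi_0-\bPsi_*\|_{\cH^k}$.

By \eqref{E:lindecay}, we can fix $T$ so that the right side of \eqref{E:limit} is less than $1/4$ for all $\mathbf\Phi(0)$ in the unit ball of $\cX_0$. Then $d(T)\le d(0)/2$ for all compatible data sufficiently close to $\bPsi_*$, since a sequence of counterexamples would contradict \eqref{E:limit}. The mass is conserved, so this estimate can be iterated. The solution is global and satisfies $d(t)\le C2^{-t/T}d(0)$. This proves (i).

\subsection{Instability}
We now measure distances from $\bPsi_*$. Let $\mathfrak P$ be the spectral projection onto the eigenvalues with positive real part. It is nonzero and has finite rank. Extend it to $\cH^k$ by composing with a bounded projection onto $\cX$, and let $|\cdot|$ denote the norm on its range. There is $\alpha_2>0$ such that, on $\cX$,
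\[
\|\mathfrak T(t)(1-\mathfrak P)\|\le Ce^{\alpha_2t},\qquad |\mathfrak P\mathbf\Phi(t)|\ge C^{-1}e^{2\alpha_2(t-\tau)}|\mathfrak P\mathbf\Phi(\tau)|\quad\text{for }t\ge\tau.
\]
Thus \eqref{E:limit} gives
\[
\limsup_j\frac{d^j(T)}{d^j(0)}\le C_1\big(e^{\alpha_2T}+|\mathfrak P\mathbf\Phi(T)|\big),
\]
with $C_1\ge1$ independent of $T$. Consider the cone of compatible states satisfying
\[
\|\bPsi-\bPsi_*\|_{\cH^k}\le3C_1|\mathfrak P(\bPsi-\bPsi_*)|.
\]
If the data of the $\bPsi^j$ lie in this cone, then $|\mathfrak P\mathbf\Phi(0)|\ge(3C_1)^{-1}$, because $\mathfrak P$ is weakly continuous. Fix $T$ so large that this implies
\[
|\mathfrak P\mathbf\Phi(T)|\ge\max\big(e^{\alpha_2T},\,3|\mathfrak P\mathbf\Phi(0)|\big).
\]
Arguing by contradiction as before, we find $\delta>0$ with the following property. Every state in the cone within $\delta$ of $\bPsi_*$ evolves, after time $T$, to a state in the cone, and $|\mathfrak P(\bPsi-\bPsi_*)|$ at least doubles. Every solution that starts in the cone, at a state other than $\bPsi_*$, therefore leaves the ball of radius $\delta$.

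By Proposition \ref{P:local}, there is a curve of compatible states through $\bPsi_*$ that is tangent to the growing eigenvector. Its points close to $\bPsi_*$ lie in the cone. This proves (ii) and completes the proof of Theorem \ref{T:main}. Corollary \ref{C:turning} follows from the theorem and Lemma \ref{L:static}. \qed

\begin{thebibliography}{99}
\bibitem{Alford} M. G. Alford, L. Bovard, M. Hanauske, L. Rezzolla, and K. Schwenzer, \emph{Viscous dissipation and heat conduction in binary neutron-star mergers}, Phys. Rev. Lett. 120 (2018), 041101.
\bibitem{Armas} J. Armas, \emph{Stable and causal frames for BDNK hydrodynamics}, arXiv:2610.28984.
\bibitem{BC} G. Bastin and J.-M. Coron, \emph{Stability and boundary stabilization of 1-D hyperbolic systems}, Birkh\"auser, 2016.
\bibitem{BDG} F. S. Bemfica, M. M. Disconzi, and P. J. Graber, \emph{Local well-posedness in Sobolev spaces for first-order barotropic causal relativistic viscous hydrodynamics}, Commun. Pure Appl. Anal. 20 (2021).
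\bibitem{BDN18} F. S. Bemfica, M. M. Disconzi, and J. Noronha, \emph{Causality and existence of solutions of relativistic viscous fluid dynamics with gravity}, Phys. Rev. D 98 (2018), 104064.
\bibitem{BDN19} F. S. Bemfica, M. M. Disconzi, and J. Noronha, \emph{Nonlinear causality of general first-order relativistic viscous hydrodynamics}, Phys. Rev. D 100 (2019), 104020.
\bibitem{BDN22} F. S. Bemfica, M. M. Disconzi, and J. Noronha, \emph{First-order general-relativistic viscous fluid dynamics}, Phys. Rev. X 12 (2022), 021044.
\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional hyperbolic partial differential equations}, Oxford University Press, 2007.
\bibitem{CY} D. A. Caballero and N. Yunes, \emph{Neutron star radial perturbations for causal, viscous relativistic fluids}, preprint, 2025.
\bibitem{Chandra} S. Chandrasekhar, \emph{The dynamical instability of gaseous masses approaching the Schwarzschild limit in general relativity}, Astrophys. J. 140 (1964), 417--433.
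\bibitem{CLW} M. Cheng, Z. Lin, and Y. Wang, \emph{Turning point principle for stability of viscous gaseous stars}, preprint.
\bibitem{Review} M. M. Disconzi, \emph{Recent developments in mathematical aspects of relativistic fluids}, arXiv:2308.09844.
\bibitem{DS} M. M. Disconzi and Y. Shao, \emph{Strongly hyperbolic quasilinear systems revisited, with applications to relativistic fluid dynamics}, arXiv:2308.09851.
\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.
\bibitem{FoSch} G. Fournodavlos and V. Schlue, \emph{On ``hard stars'' in general relativity}, Ann. Henri Poincar\'e 20 (2019).
\bibitem{FS} H. Freist\"uhler and M. Sroczinski, \emph{Nonlinear stability of first-order relativistic viscous hydrodynamics}, arXiv:2406.00673.
\bibitem{GS} Y. Guo and W. A. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995), 861--894.
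\bibitem{HL} M. Had\v zi\'c and Z. Lin, \emph{Turning point principle for relativistic stars}, Comm. Math. Phys. 387 (2021).
\bibitem{HLR} M. Had\v zi\'c, Z. Lin, and G. Rein, \emph{Stability and instability of self-gravitating relativistic matter distributions}, Arch. Ration. Mech. Anal. 241 (2021).
\bibitem{HTWW} B. K. Harrison, K. S. Thorne, M. Wakano, and J. A. Wheeler, \emph{Gravitation theory and gravitational collapse}, University of Chicago Press, 1965.
\bibitem{HiLi83} W. A. Hiscock and L. Lindblom, \emph{Stability and causality in dissipative relativistic fluids}, Ann. Physics 151 (1983), 466--496.
\bibitem{HiLi85} W. A. Hiscock and L. Lindblom, \emph{Generic instabilities in first-order dissipative relativistic fluid theories}, Phys. Rev. D 31 (1985), 725--733.
\bibitem{JT} J. Jang and I. Tice, \emph{Instability theory of the Navier-Stokes-Poisson equations}, Anal. PDE 6 (2013).
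\bibitem{KE} S. Kind and J. Ehlers, \emph{Initial-boundary value problem for the spherically symmetric Einstein equations for a perfect fluid}, Classical Quantum Gravity 10 (1993).
\bibitem{Kovtun} P. Kovtun, \emph{First-order relativistic hydrodynamics is stable}, J. High Energy Phys. 10 (2019), 034.
\bibitem{LXZ} T. Luo, Z. Xin, and H. Zeng, \emph{On nonlinear asymptotic stability of the Lane-Emden solutions for the viscous gaseous star problem}, Adv. Math. 291 (2016), 90--182.
\bibitem{MZ} C. Mascia and K. Zumbrun, \emph{Stability of large-amplitude shock profiles of general relaxation systems}, SIAM J. Math. Anal. 37 (2005).
\bibitem{MiaoSh} S. Miao and S. Shahshahani, \emph{Well-posedness for the free boundary hard phase model in general relativity}, Adv. Math. (2024).
\bibitem{MS} C. W. Misner and D. H. Sharp, \emph{Relativistic equations for adiabatic, spherically symmetric gravitational collapse}, Phys. Rev. 136 (1964), B571--B576.
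\bibitem{Patel} T. Patel, H. V. Hirvonen, F. S. Bemfica, M. M. Disconzi, J. Noronha, and J.-F. Paquet, \emph{Mathematical foundations and numerical simulations of BDNK hydrodynamics: from heavy-ion collisions to astrophysics}, arXiv:2611.09582.
\bibitem{RM} J. B. Rauch and F. J. Massey, \emph{Differentiability of solutions to hyperbolic initial-boundary value problems}, Trans. Amer. Math. Soc. 189 (1974), 303--318.
\bibitem{RS} A. D. Rendall and B. G. Schmidt, \emph{Existence and properties of spherically symmetric static fluid bodies with a given equation of state}, Classical Quantum Gravity 8 (1991), 985--1000.
\bibitem{SK} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985), 249--275.
\bibitem{Shum} H. L. H. Shum et al., \emph{Neutron star evolution with BDNK viscous hydrodynamics framework}, arXiv:2509.15303.
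\bibitem{Witten} E. Witten, \emph{Cosmic separation of phases}, Phys. Rev. D 30 (1984), 272--285.
\end{thebibliography}

\end{document}
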